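# Real determinacy implies AD⁺

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove in ZF that if AD holds and every relation on the reals can be uniformized, then every set of reals is Suslin. Consequently $\mathsf{AD}_{\mathbb R}$ implies $\mathsf{AD}^+$. Both results were previously known under the additional hypothesis of Dependent Choice. They follow from a local theorem: under $\mathsf{AD}+\mathsf{DC}_{\mathbb R}$, a set with an $\infty$-Borel code $S$ is Suslin unless every set of reals is ordinal definable from $S$ and a real.

## 1. Introduction

Let $\mathsf{Unif}$ be the statement that every relation on the reals can be uniformized. The axiom $\mathsf{AD}_{\mathbb R}$, determinacy of games with real moves, implies $\mathsf{AD}+\mathsf{Unif}$. Woodin's axiom $\mathsf{AD}^+$ is the conjunction of:

- $\mathsf{DC}_{\mathbb R}$;
- every set of reals is $\infty$-Borel;
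- *ordinal determinacy*: if $\kappa<\Theta$, $\pi:\kappa^\omega\to\mathbb R$ is continuous and $A\subseteq\mathbb R$, then the game on $\kappa$ with payoff $\pi^{-1}[A]$ is determined.

### Previous results

By work of Becker, Martin and Woodin, the following are equivalent in $\mathsf{ZF}+\mathsf{AD}+\mathsf{DC}$: $\mathsf{AD}_{\mathbb R}$; $\mathsf{Unif}$; every set of reals is Suslin. See [1], [10], and the statement in [2, §2.2]. It follows that $\mathsf{AD}_{\mathbb R}+\mathsf{DC}$ implies $\mathsf{AD}^+$.

Woodin also showed that $\mathsf{AD}+\mathsf{Unif}$ makes every set of reals $\infty$-Borel (see [3, Chapter 3]). Kechris [5] showed that $\mathsf{AD}+\mathsf{Unif}$ is equivalent to $\mathsf{AD}^{1/2}_{\mathbb R}$, determinacy of games in which one player plays reals and the other integers.

The hypothesis DC is sometimes left tacit when these results are quoted, but it is a real restriction. By Solovay [14], $\mathsf{AD}_{\mathbb R}$ does not imply DC, and $\Theta$ has cofinality $\omega$ in its minimal model. The Becker–Woodin argument uses closure points of the Wadge hierarchy below $\Theta$, and obtains them from $\operatorname{cf}(\Theta)>\omega$. Whether $\mathsf{AD}_{\mathbb R}$ alone implies $\mathsf{AD}^+$ has remained open; see [9], [10].

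### New results

**Theorem A** ($\mathsf{ZF}+\mathsf{AD}+\mathsf{Unif}$). *Every set of reals is Suslin, and $\mathsf{AD}^+$ holds. In particular, $\mathsf{ZF}+\mathsf{AD}_{\mathbb R}$ proves $\mathsf{AD}^+$.*

Martin and Woodin proved that if AD holds and every set of reals is Suslin, then $\mathsf{AD}_{\mathbb R}$ holds ([15, §9], [10]). We use their theorem only for the following corollary.

**Corollary.** *In $\mathsf{ZF}+\mathsf{AD}$, the statements $\mathsf{AD}_{\mathbb R}$, $\mathsf{AD}^{1/2}_{\mathbb R}$, $\mathsf{Unif}$, and "every set of reals is Suslin" are equivalent.*

Theorem A follows from a dichotomy that assumes neither uniformization nor ordinal determinacy.

**Theorem B** ($\mathsf{ZF}+\mathsf{AD}+\mathsf{DC}_{\mathbb R}$). *Suppose that $B\subseteq\mathbb R$ has an $\infty$-Borel code $S$. Then either $B$ is Suslin, or every set of reals is a section of a set with an $\mathrm{OD}_S$ $\infty$-Borel code.*

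For example, if some set of reals fails to be $\infty$-Borel, then all $\infty$-Borel sets are Suslin. We do not settle whether AD alone implies $\mathsf{AD}^+$.

### Method

We start from the method of Ikegami and Trang [4, §4], which goes back to Woodin. One forms Vopěnka algebras on countable sets of reals and takes their ultraproduct by a fine measure. This shows that definable $\infty$-Borel codes are closed under real quantification. We also use the representation of measures by ordinals in [4, §5], which is due to Kunen.

We apply these tools to the algebra of sets with $\mathrm{OD}_S$ codes. The main new step is Theorem 6.1: if this algebra is bounded in the Wadge order, then it has a countable Wadge-cofinal subset. This replaces the closure points of the Becker–Woodin argument. Section 7 then produces Suslin representations by adapting ideas of Woodin, Becker and Kechris.

## 2. Conventions and standard facts

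We write $\mathbb R=\omega^\omega$. Finite and countable products of $\mathbb R$, also with factors $\omega$, are identified recursively with $\mathbb R$. The projection of $A\subseteq\mathbb R^2$ is $\mathrm pA$, and $A_z=\{x:(z,x)\in A\}$ is a *section* of $A$. We write $\neg A$ for the complement and $\oplus$ for the join.

The letter $c$ ranges over $2^\omega$, and $d$ ranges over Turing degrees, regarded as subsets of $2^\omega$. For $c\in d$ put
$$\mathbb R_c=\mathbb R_d=\{x\in\mathbb R:x\le_Tc\}.$$
The Turing functionals are $\Phi_i$. The assertion $\Phi_i^c\in A$ includes the assertion that $\Phi_i^c$ is total. Put $f_z(x)=\Phi_{z(0)}^{z\oplus x}$. Every continuous function is some $f_z$, and $(z,x)\mapsto f_z(x)$ is continuous on its domain.

$\mathrm{OD}_S$ is the class of sets definable from $S$ and ordinals. It carries a canonical wellorder.

Facts (F1)–(F6) below hold in $\mathsf{ZF}+\mathsf{DC}+\mathsf{AD}$.

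**(F1)** Every subset of a Polish space has the Baire property, and every wellorderable set of reals is countable. Hence, if a poset in an inner model of ZFC is countable in $V$, there are generic filters over that model through every condition.

**(F2)** (Wadge, Martin, Monk, Steel, Van Wesep; see [16].) Write $\le_w$ for continuous reducibility. For all $A,B$, either $A\le_wB$ or $B\le_w\neg A$. The Wadge degrees, identified with their duals, are wellordered; $\mathsf{DC}_{\mathbb R}$ suffices for this. If $A\le_w\neg A$, then $A$ is Wadge equivalent to a countable join of sets of smaller rank.

**(F3)** (Martin; see [11, Lemma 3.5].) The cone filter $\mu$ on the degrees is a countably complete ultrafilter. A set $X\subseteq2^\omega$ is *cofinal* if every real is recursive in a member of $X$. A perfect tree $P\subseteq2^{<\omega}$ is *pointed* if it is recursive in each of its branches. In that case $[P]$ meets every degree above $P$. If a countable union is cofinal, then one of its terms contains $[P]$ for a pointed $P$.

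For degrees, "almost every" (a.e.) refers to $\mu$. By DC, the ultrapower of the ordinals by $\mu$ is wellfounded. We write $[f]$ for the ordinal represented by $f$.

**(F4)** (The Coding Lemma, [12, 7D.5].) Let $\pi$ map a set of reals onto $\beta$, and let $Z_\xi\subseteq\mathbb R$ for $\xi<\beta$. There is a set $C\subseteq\operatorname{dom}(\pi)\times\mathbb R$ such that:

- $(w,y)\in C$ implies $y\in Z_{\pi(w)}$;
- if $Z_\xi\ne\emptyset$, there is $(w,y)\in C$ with $\pi(w)=\xi$;
- $C$ is $\boldsymbol\Sigma^1_1$ in the prewellordering of $\pi$ and its strict part.

The last pointclass has a universal set. In particular, $\mathcal P(\beta)$ is a surjective image of $\mathbb R$.

**(F5)** (The analytic case of the Kunen–Martin theorem; see [12].) A wellfounded $\Sigma^1_1(r)$ relation on $\mathbb R$ has rank less than $\omega_1^{L[r]}$.

An *$\infty$-Borel code*, or simply a *code*, is a propositional formula $t$ built from the atoms "$x(n)=m$" by negations and ordinal-indexed disjunctions. It defines a set of reals $\operatorname{set}(t)$. We identify codes with sets of ordinals in a canonical way. The statement $x\in\operatorname{set}(t)$ is absolute to $L[t,x]$. Conversely (see [10]):

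**(F6)** If $T$ is a set of ordinals and $\varphi$ is a formula with ordinal parameters, then $\{x:L[T,x]\models\varphi(T,x)\}$ has an $\mathrm{OD}_T$ code.

Finally, under $\mathsf{AD}+\mathsf{DC}_{\mathbb R}$, the model $L(S,E,\mathbb R)$ satisfies $\mathsf{ZF}+\mathsf{DC}+\mathsf{AD}$ for every set of ordinals $S$ and every $E\subseteq\mathbb R$. It satisfies DC because it is a definable image of $\mathrm{Ord}\times\mathbb R$. This lets us use DC locally.

**In Sections 3–7 we assume $\mathsf{ZF}+\mathsf{DC}+\mathsf{AD}$, except in Proposition 3.3.**

## 3. Codes from countable posets

**Lemma 3.1.** *Let $(t_d)$ be a family of codes indexed by the degrees. Then*
$$X=\{x:x\in\operatorname{set}(t_d)\text{ for a.e. }d\}$$
*is $\infty$-Borel. If each $t_d$ is $\mathrm{OD}_{S,d}$, then $X$ has an $\mathrm{OD}_S$ code.*

*Proof.* Regard $t_d$ as a set of ordinals, and put $t_\infty=\{[f]:f(d)\in t_d\text{ a.e.}\}$. The models $L[t_d,x]$ have uniformly definable wellorders, so Łoś's theorem holds for their ultraproduct. That ultraproduct is wellfounded and collapses to $L[t_\infty,x]$. Thus
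$$x\in X\iff L[t_\infty,x]\models x\in\operatorname{set}(t_\infty).$$
If $t_d$ is the $\alpha(d)$-th element of $\mathrm{OD}_{S,d}$, then $t_\infty$ is definable from $S$ and $[\alpha]$. ∎

A *system* is a tuple $\mathfrak q=(Q,\le,b,(D_i)_{i\in I})$, where $Q$ and $I$ are countable wellordered sets, $\le$ is a partial order on $Q$, $b:\omega^2\to Q$, and $D_i\subseteq Q$. We identify $Q$ and $I$ with their order types, and put $\zeta(\mathfrak q)=\max(Q,I,\omega)$.

Let $\operatorname{set}(\mathfrak q)$ consist of the reals $x$ for which some filter on $Q$ meets every $D_i$ and contains $b(n,x(n))$ for every $n$.

**Lemma 3.2.** *Both $\operatorname{set}(\mathfrak q)$ and its projection are $\Sigma^1_1$ in any real coding $\mathfrak q$, and both have $\mathrm{OD}_{\mathfrak q}$ codes.*

*Proof.* The first assertion is immediate. A $\operatorname{Col}(\omega,\zeta(\mathfrak q))$-generic extension of $L[\mathfrak q,x]$ contains a real coding $\mathfrak q$. By (F1) and $\Sigma^1_1$ absoluteness, $x$ belongs to the set in question exactly when this is forced over $L[\mathfrak q,x]$. Apply (F6). ∎

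The next result is Woodin's. We include a proof to make clear that it does not need DC.

**Proposition 3.3** ($\mathsf{ZF}+\mathsf{AD}+\mathsf{Unif}$). *Every $A\subseteq\mathbb R$ is $\infty$-Borel.*

*Proof.* Consider a Boolean algebra $\mathbb B$ with universe $\omega$, together with $b:\omega^2\to\mathbb B$ such that $b(n,m)\wedge b(n,m')=0$ for $m\ne m'$. In its Stone space put
$$A^*=\{G:\exists x\in A\ \forall n\ \ b(n,x(n))\in G\}.$$
Let $O$ be the set of nonzero $q$ such that $A^*$ is comeager in the basic open set given by $q$. By the Baire property, there are dense sets $D_k\subseteq\mathbb B\setminus\{0\}$ such that every ultrafilter $G$ meeting all of them satisfies
$$G\in A^*\iff G\cap O\ne\emptyset.\tag{1}$$
By $\mathsf{Unif}$, fix a function $F$ choosing such a sequence $(D_k)$ for each $(\mathbb B,b)$.

Since $\mathsf{Unif}$ implies $\mathsf{DC}_{\mathbb R}$, the model $L(A,F,\mathbb R)$ satisfies DC. Work there. Let $\mathbb B_d$ be the algebra of $\mathrm{OD}_{A,F,d}$ subsets of $\mathbb R_d$, with $b(n,m)=\{x\in\mathbb R_d:x(n)=m\}$. It is canonically wellordered and countably infinite. Define $A^*$ and $O$ for it as above.

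For each bijection $h:\omega\to\mathbb B_d$, the function $F$ provides dense sets $D_k^h\subseteq\mathbb B_d\setminus\{\emptyset\}$. These bijections form a Polish space. For each finite injective sequence $p$ from $\mathbb B_d$, put
$$D_{p,k}=\{q:\{h\supseteq p:q\in D_k^h\}\text{ is nonmeager}\}.$$
By the Baire category theorem, $D_{p,k}$ is dense.

Suppose an ultrafilter $G$ meets every $D_{p,k}$. For each $k$, the set $\{h:G\cap D_k^h\ne\emptyset\}$ is nonmeager in every basic open set, so it is comeager. Some $h$ therefore works for all $k$, and $G$ satisfies (1).

For $x\in\mathbb R_d$, the ultrafilter $G_x=\{q:x\in q\}$ meets every $D_{p,k}$. Indeed, $\bigcup D_{p,k}$ belongs to $\mathbb B_d$, so by density it equals $\mathbb R_d$.

Form a system $\mathfrak q_d$ on $\mathbb B_d\setminus\{\emptyset\}$. The sets to be met are $O$, all the $D_{p,k}$, and all the sets $\{q,\mathbb R_d\setminus q\}\setminus\{\emptyset\}$. The preceding two paragraphs give
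$$A\cap\mathbb R_d\subseteq\operatorname{set}(\mathfrak q_d)\subseteq A.$$
Lemmas 3.2 and 3.1 now give a code for $A$. ∎

## 4. The algebra of sets with definable codes

Fix a set of ordinals $S$ until the end of Section 7. Let
$$\mathcal A=\{\operatorname{set}(t):t\text{ is an }\mathrm{OD}_S\text{ code}\}.$$
This family is closed under complements. By choosing least codes, we see that it is closed under unions of $\mathrm{OD}_S$ wellordered sequences. By (F6), it contains the arithmetical sets and is closed under preimages by partial recursive functions.

Since $\mathcal A$ is a set, we can fix an $\mathrm{OD}_S$ set of ordinals $T$ such that every member of $\mathcal A$ has a code in $L[T]$. For $c\in d$ write
$$M_c=M_d=L[T,c].$$

Let
$$Q_d=\{A\cap\mathbb R_d:A\in\mathcal A\}\setminus\{\emptyset\},$$
ordered by inclusion. Every $\mathrm{OD}_S$ partition $(A_\xi)$ of $\mathbb R$ into members of $\mathcal A$ induces a partition $\{A_\xi\cap\mathbb R_d\}_\xi\setminus\{\emptyset\}$ of $\mathbb R_d$. Let $\Pi_d$ be the set of these induced partitions.

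Such a partition is determined by the trace on $\mathbb R_d^2$ of $\bigcup_\xi A_\xi\times A_\xi\in\mathcal A$. So $\Pi_d$ injects canonically into $Q_d$. Both sets are wellordered, uniformly in $S$ and $d$, and both are countable by (F1).

Given **any** sequence $\vec A=(A_n)_{n<\omega}$ from $\mathcal A$, define a system $\mathfrak q_d(\vec A)$ on $Q_d$. Put $b(n,m)=\{x\in\mathbb R_d:x(n)=m\}$. The sets to be met are the members of $\Pi_d$, followed by the sets $\{A_n\cap\mathbb R_d\}\setminus\{\emptyset\}$ for $n<\omega$.

**Lemma 4.1.** $\ \mathbb R_d\cap\bigcap_nA_n\subseteq\operatorname{set}(\mathfrak q_d(\vec A))\subseteq\bigcap_nA_n$.

*Proof.* The first inclusion is witnessed by the filters $\{q:x\in q\}$. For the second, let $G$ witness that $x\in\operatorname{set}(\mathfrak q_d(\vec A))$. It suffices to show, by induction on $\mathrm{OD}_S$ codes, that for all $A\in\mathcal A$,
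$$x\in A\iff A\cap\mathbb R_d\in G.$$
For atoms, use that $G$ contains each $b(n,x(n))$ and has no two disjoint members. For complements, use the partition $\{A,\neg A\}$.

Suppose $A=\bigcup_\xi E_\xi$ is given by an $\mathrm{OD}_S$ disjunction. If the trace of some $E_\xi$ is in $G$, so is the trace of $A$. For the converse, use the partition consisting of $\neg A$ and the sets $E_\xi\setminus\bigcup_{\eta<\xi}E_\eta$. ∎

The next lemma is our version of the key lemma of [4, §4].

**Lemma 4.2.** *$\mathcal A$ is closed under real quantifiers.*

*Proof.* Let $\vec A$ be constantly $A\in\mathcal A$. Then $\mathfrak q_d(\vec A)$ is $\mathrm{OD}_{S,d}$. By Lemma 4.1, $x\in\mathrm pA$ if and only if $x\in\mathrm p\operatorname{set}(\mathfrak q_d(\vec A))$ for a.e. $d$. Apply Lemmas 3.2 and 3.1. ∎

Let $\Lambda$ be the family of sections of members of $\mathcal A$. Equivalently, $\Lambda$ consists of the sets Wadge reducible to a member of $\mathcal A$. It is closed under Boolean operations, continuous preimages and real quantifiers. Each member of $\Lambda$ has a code in $M_c$ for a cone of $c$.

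An *antichain* will mean an $\mathrm{OD}_S$ wellordered sequence of pairwise disjoint nonempty members of $\mathcal A$. Let
$$\lambda=\text{the least ordinal that is not the length of an antichain}.$$
The lengths of antichains are closed downward and under successor, so $\lambda$ is a limit ordinal.

**Lemma 4.3.** *$\mathcal A$ has no Wadge-largest member. It has an $\mathrm{OD}_S$ enumeration $(A_\alpha)_{\alpha<\lambda}$ without repetitions such that $A_\alpha\le_wA_\beta\oplus\neg A_\beta$ whenever $\alpha\le\beta$.*

*Proof.* For $A\in\mathcal A$, the set $\{z:f_z\text{ is total and }f_z(z)\notin A\}$ belongs to $\mathcal A$ and is not reducible to $A$.

Order $\mathcal A$ first by Wadge rank and then by the $\mathrm{OD}_S$ wellorder. Fix $A\in\mathcal A$. For each predecessor $E$ of $A$, the set
$$\{z:f_z\text{ is total and }f_z^{-1}[A\oplus\neg A]=E\}$$
is nonempty, and it belongs to $\mathcal A$ by Lemma 4.2. These sets form an antichain. So the order type $\beta$ of $\mathcal A$ is at most $\lambda$.

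If $\beta<\lambda$, take an antichain $(N_\xi)_{\xi<\beta}$. Then $\bigcup_{\xi<\beta}N_\xi\times A_\xi$ is a Wadge-largest member of $\mathcal A$, a contradiction. ∎

The prewellordering given by an antichain, and its strict part, belong to $\mathcal A$. So (F4) takes the following form.

**Lemma 4.4.** *For each antichain $(N_\xi)_{\xi<\beta}$ there is $H\in\mathcal A$ with the following property. Put*
$$H(u,\xi)=\{y:\exists w\in N_\xi\ (u,w,y)\in H\}.$$
*For every sequence $(Z_\xi)_{\xi<\beta}$ of sets of reals, there is a real $u$ such that each $H(u,\xi)$ is a subset of $Z_\xi$, and is nonempty if $Z_\xi$ is.* ∎

## 5. Pointed trees

We will repeatedly use the following observation.

> $(*)$ A function from the degrees into $\mathrm{OD}_S$ is determined modulo $\mu$ by $S$ and one ordinal. Hence anything definable from its class modulo $\mu$ and $\mathrm{OD}_S$ parameters is $\mathrm{OD}_S$.

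For an arbitrary function $a$ from the degrees to $\mathcal A$, put
$$\Psi(a)=\{P\text{ pointed}:[P]\cap d\cap a(d)\ne\emptyset\text{ for a.e. }d\}.$$
Equivalently, a pointed $P$ is in $\Psi(a)$ when $\{c\in[P]:c\in a(\deg c)\}$ is cofinal. The next proof is in essence the definability of forcing with pointed trees, a forcing that Woodin used to study cone ultrapowers.

**Lemma 5.1.** $\Psi(a)\in\mathcal A$.

*Proof.* Write $a(d)=\operatorname{set}(t(d))$, where $t(d)$ is an $\mathrm{OD}_S$ code. We argue for all such functions $t$ by induction on $[d\mapsto\operatorname{rank}t(d)]$. The set of pointed trees is $\Pi^1_1$, so it belongs to $\mathcal A$. One of three cases holds for a.e. $d$.

*Atom.* By countable completeness, $t(d)$ is a.e. a fixed atom $t$. Then $\Psi(a)$ is the set of pointed $P$ with $[P]\cap\operatorname{set}(t)\ne\emptyset$.

*Negation.* Write $a(d)=\neg a'(d)$. By (F3), a pointed $P$ is in $\Psi(a)$ if and only if some pointed $P'\subseteq P$ is not in $\Psi(a')$. Apply the induction hypothesis and Lemma 4.2.

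*Disjunction.* Write $t(d)=\bigvee_{\xi<\eta(d)}t_\xi(d)$. Choosing the least suitable $\xi$ for each degree gives
$$\Psi(a)=\bigcup_{[f]<[\eta]}\Psi\bigl(d\mapsto\operatorname{set}(t_{f(d)}(d))\bigr).$$
Each term is in $\mathcal A$ by induction, and the sequence of terms is $\mathrm{OD}_S$ by $(*)$. ∎

**Lemma 5.2.**

(a) *The ultraproduct $\prod_dQ_d/\mu$ injects into $\lambda$.*

(b) *If $f(d)<\omega_1^{M_d}$ for a.e. $d$, then $[f]<\lambda$.*

*Proof.* (a) Given $q\in\prod_dQ_d$, let $a(d)$ be the least member of $\mathcal A$ with trace $q(d)$. Put $a_i(d)=\{c:\Phi_i^c\in a(d)\}$. The set $\bigoplus_i\Psi(a_i)$ depends only on the class of $q$. It belongs to $\mathcal A$ by Lemma 5.1 and $(*)$.

Suppose $q$ and $q'$ have different classes, say $q(d)\not\subseteq q'(d)$ a.e. By (F3), there are $i$ and a pointed $P$ such that
$$\Phi_i^c\in q(\deg c)\setminus q'(\deg c)\qquad\text{for all }c\in[P].$$
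Then $P\in\Psi(a_i)\setminus\Psi(a_i')$. We thus have an injection into $\mathcal A$, and Lemma 4.3 applies.

(b) We may assume $f(d)>0$ a.e. Let $E(n,\xi,\beta)$ be the set of $c$ such that $\beta$ is countable in $L[T,c]$ and the least surjection $\omega\to\beta$, in the canonical wellorder of $L[T,c]$, sends $n$ to $\xi$. By (F6), this set is in $\mathcal A$.

For $[g]<[f]$, let $N_{[g]}$ consist of the pairs $(n,P)$ such that $P$ is pointed and
$$[P]\cap d\subseteq E(n,g(d),f(d))\quad\text{for a.e. }d.$$
This condition says that $P\notin\Psi(d\mapsto\neg E(n,g(d),f(d)))$. By Lemma 5.1 and $(*)$, the sets $N_{[g]}$ form an $\mathrm{OD}_S$ sequence in $\mathcal A$.

They are nonempty by (F3). They are pairwise disjoint because $[P]\cap d\ne\emptyset$ for a.e. $d$. So they form an antichain of length $[f]$. ∎

We need the standard fact that $M_c\models\mathsf{CH}$ for a cone of $c$ (see [8]). Here is the argument. Given $z$, force CH over $M_z$ by adding a subset $X$ of $\omega_1^{M_z}$ with countable conditions. Then code $X$ by a real $y$, using almost disjoint forcing with a family in $M_z$. This second forcing is ccc of size $\aleph_1$, so it preserves CH. The generics exist by (F1), and the resulting model is $M_{z\oplus y}$. Thus CH holds cofinally, hence on a cone.

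**Lemma 5.3.** *Let $X\subseteq2^\omega$ be cofinal, and let $g$ be a function with $g(c)\in\mathcal P(\omega)\cap M_c$ for $c\in X$. There is $A\in\mathcal A$ such that*
$$g(c)=\{k:(k,c)\in A\}$$
*for cofinally many $c\in X$.*

*Proof.* Restrict to a cone on which CH holds. Let $\beta(c)$ be the position of $g(c)$ in the $L[T,c]$-least enumeration of $\mathcal P(\omega)\cap M_c$ in type $\omega_1^{M_c}$. Put
$$f(d)=\min\{\beta(c):c\in X\cap d\},$$
which is defined for a.e. $d$. Shrink $X$ to the cofinal set on which $\beta(c)=f(\deg c)$.

By Lemma 5.2(b), there is an antichain $(N_\xi)_{\xi\le[f]}$. Put $s_d=\{\xi:N_\xi\cap\mathbb R_d\ne\emptyset\}$. Each $\xi\le[f]$ belongs to $s_d$ for a.e. $d$. Therefore
$$\xi\longmapsto[d\mapsto\operatorname{otp}(s_d\cap\xi)]$$
is strictly increasing, and its value at $[f]$ is at least $[f]$. It follows that $f(d)<\operatorname{otp}(s_d)$ for a.e. $d$.

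By (F3), there is a single $i$ such that, for cofinally many $c\in X$, the real $\Phi_i^c$ belongs to some $N_\xi$ and
$$\beta(c)=\operatorname{otp}(s_{\deg c}\cap\xi).$$
Let $T'$ be an $\mathrm{OD}_S$ set of ordinals coding $T$ and a sequence of codes for the $N_\xi$. For these $c$, the displayed equation defines $\beta(c)$, and hence $g(c)$, uniformly in $L[T',c]$. Apply (F6). ∎

For $D\subseteq\mathbb R$, put
$$J_D(c)=\{i:\Phi_i^c\in D\}.$$

**Corollary 5.4.**

(a) *$D\in\Lambda$ if and only if $J_D(c)\in M_c$ for a cone of $c$.*

(b) *Suppose $\{A^n:n<\omega\}\subseteq\mathcal A$ is Wadge cofinal in $\mathcal A$. For a cone of $c$, every subset of $\omega$ in $M_c$ is recursive in some $J_{A^n}(c)$.*

*Proof.* (a) If $D\in\Lambda$, then $D$ has a code in $M_c$ on a cone, which gives the forward direction. Conversely, Lemma 5.3 and (F3) give $A\in\mathcal A$ and a pointed $P$ with $J_D(c)=\{i:(i,c)\in A\}$ on $[P]$. Then
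$$x\in D\iff\exists c\in[P]\ \exists i\ \bigl(\Phi_i^c=x\wedge(i,c)\in A\bigr),$$
so $D\in\Lambda$.

(b) Otherwise, on a cofinal set of $c$, let $g(c)$ be the $L[T,c]$-least counterexample. Take $A$ from Lemma 5.3, and a reduction $f_z$ of $A$ to some $A^n$. For every $c\ge_Tz$, the set $\{k:(k,c)\in A\}$ is recursive in $J_{A^n}(c)$. This is a contradiction. ∎

## 6. Countable cofinality

**Theorem 6.1.** *If $\Lambda\ne\mathcal P(\mathbb R)$, then $\operatorname{cf}(\lambda)=\omega$.*

*Proof.* Suppose $\operatorname{cf}(\lambda)>\omega$. We will construct a normal measure on $\lambda$ and use it to build an antichain of length $\lambda$.

**Step 1: indices for members of $\Lambda$.** Let $W$ have least Wadge rank among the sets outside $\Lambda$. By Wadge's lemma, every member of $\Lambda$ reduces to both $W$ and $\neg W$. In particular, $\mathbb R$ maps onto $\mathcal A$, so $\lambda<\Theta$.

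By Lemma 4.3 and our cofinality assumption, $\Lambda$ is closed under countable joins. Hence $W\not\le_w\neg W$, by (F2). By the minimality of $W$,
$$E\in\Lambda\iff E\le_wW\text{ and }E\le_w\neg W.\tag{2}$$

Let $C$ be the set of pairs $x=(z,z')$ such that $f_z$ and $f_{z'}$ are total and $f_z^{-1}[W]=f_{z'}^{-1}[\neg W]$. Denote this common set by $E_x$, and put
$$|x|=\min\{\alpha:E_x\le_wA_\alpha\}.$$
By Lemma 4.3, these ordinals are unbounded in $\lambda$. By (2),
$$k:\mathbb R\to C\text{ continuous}\quad\Longrightarrow\quad\{(y,w):w\in E_{k(y)}\}\in\Lambda.\tag{3}$$

**Step 2: if $X\subseteq C$ and $X\in\Lambda$, then $\{|x|:x\in X\}$ is bounded in $\lambda$.**

We first show that, for a cone of $c$, every sequence $(x_n)\le_Tc$ of members of $C$ satisfies
$$\{(n,i):\Phi_i^c\in E_{x_n}\}\in M_c.\tag{4}$$
Otherwise, (F3) gives $j$ and a pointed $P$ such that $\Phi_j^c$ is a counterexample for every $c\in[P]$. Let $r:\mathbb R\to[P]$ be a continuous retraction. The function $k(n,y)=(\Phi_j^{r(y)})_n$ is continuous with values in $C$. By (3), the set
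$$\{(n,y,w):w\in E_{k(n,y)}\}$$
is in $\Lambda$. It therefore has a code in $M_c$ for all $c\in[P]$ of sufficiently large degree. For such $c$, the sequence $\Phi_j^c$ satisfies (4), a contradiction.

Now let $X\subseteq C$ be a nonempty member of $\Lambda$, and put
$$D=\{(x,w):x\in X\wedge w\in E_x\}.$$
Take $c$ of sufficiently large degree. Since $J_X(c)\in M_c$, the model $M_c$ contains an enumeration $(x_n)$ of $X\cap\mathbb R_c$. Choose $c'\in M_c$ computing both $c$ and this enumeration. Then $M_{c'}=M_c$.

Apply (4) at $c'$. The set it provides determines, inside $M_c$, which pairs in $\mathbb R_c^2$ belong to $D$. Thus $J_D(c)\in M_c$. By Corollary 5.4(a), $D\in\Lambda$. If $D\le_wA_\alpha$, then $|x|\le\alpha$ for all $x\in X$.

**Step 3: there is an ordinal definable normal measure on $\lambda$.** We use a game of the kind introduced by Solovay and Moschovakis.

Call a continuous $\tau:\mathbb R^\omega\to\mathbb R^\omega$ a *witness* for $Y\subseteq\lambda$ if, for every $\vec x$:

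1. whenever $x_0,\dots,x_n\in C$, also $\tau(\vec x)_n\in C$;
2. if every $x_n\in C$, then $\sup_n\max(|x_n|,|\tau(\vec x)_n|)\in Y$.

Let $U$ be the family of subsets of $\lambda$ that have a witness.

Given $Y$, consider the integer game in which I produces $\vec x$ and II produces $\vec y$. If some term of $x_0,y_0,x_1,y_1,\dots$ is outside $C$, the owner of the first such term loses. Otherwise II wins exactly when $\sup_n\max(|x_n|,|y_n|)\in Y$. This supremum is below $\lambda$. A winning strategy for II gives a witness for $Y$, and one for I gives a witness for $\lambda\setminus Y$. So $U$ contains $Y$ or its complement.

Next let $Y_\xi\in U$ for $\xi<\beta$, where $\beta<\lambda$. We show that $\bigcap_\xi Y_\xi$ is unbounded. By Lemma 4.4, there is $Z\in\Lambda$ such that each $f_z$ with $z\in Z$ is a witness for some $Y_\xi$, and each $Y_\xi$ has such a witness.

Choose $x_0\in C$ with $|x_0|$ as large as desired. Given $x_0,\dots,x_n\in C$, the set
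$$X_n=\{f_z(\vec v)_n:z\in Z,\ \vec v\in\mathbb R^\omega,\ v_i=x_i\text{ for }i\le n\}$$
belongs to $\Lambda$ and is contained in $C$. By Step 2, choose $x_{n+1}\in C$ with $|x_{n+1}|>|y|$ for all $y\in X_n$. Then $\sup_n|x_n|$ belongs to every $Y_\xi$.

These two properties show that $U$ is a nonprincipal $\lambda$-complete ultrafilter. By DC, there is a function $h:\lambda\to\lambda$ that is least modulo $U$ among those not constant on a set in $U$. Replace $U$ by its image under $h$. Then $U$ is also *normal*: every regressive function is constant on a set in $U$.

Definability follows by Kunen's argument. By (F4), there is a surjection $z\mapsto Y^z$ from $\mathbb R$ onto $U$. Put
$$g(d)=\min\bigcap_{z\in\mathbb R_d}Y^z.$$
Then $Y\in U$ if and only if $g(d)\in Y$ for a.e. $d$. So $U$ is definable from the ordinal $[g]$.

**Step 4: the contradiction.** Put $\mathcal A_\gamma=\{A_\alpha:\alpha<\gamma\}$. By normality, for $U$-almost all $\gamma$, the family $\mathcal A_\gamma$ is a Boolean algebra containing all the sets $\{x:x(n)=m\}$.

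Fix such a $\gamma$. Some $\mathrm{OD}_S$ sequence from $\mathcal A_\gamma$ has union outside $\mathcal A_\gamma$, since otherwise induction on codes would give $\mathcal A_\gamma=\mathcal A$. Take such a sequence of minimal length. Its proper partial unions lie in $\mathcal A_\gamma$. Subtract from each term the union of its predecessors, and discard empty terms. The result is an antichain of members of $\mathcal A_\gamma$ whose union is outside $\mathcal A_\gamma$.

Let $(N_\xi^\gamma)_{\xi<\eta_\gamma}$ be the $\mathrm{OD}_S$-least antichain with these properties. Each $N_\xi^\gamma$ has index less than $\gamma$ in our enumeration of $\mathcal A$.

Suppose $\eta_\gamma<\gamma$ for $U$-almost all $\gamma$. By normality, the length is constant on a set in $U$, and so is each individual term. By $\lambda$-completeness, the whole antichain is constant on a set in $U$. Its union is a fixed member of $\mathcal A$, so it lies in $\mathcal A_\gamma$ for all large $\gamma$. This is impossible.

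Hence $\eta_\gamma\ge\gamma$ for $U$-almost all $\gamma$. For each $\xi<\lambda$, normality gives a set $N_\xi$ with $N_\xi^\gamma=N_\xi$ for $U$-almost all $\gamma$. These sets are nonempty, pairwise disjoint members of $\mathcal A$. Their sequence is $\mathrm{OD}_S$ because $U$ is ordinal definable. This is an antichain of length $\lambda$, a contradiction. ∎

## 7. Suslin representations

Let $\Sigma$ be the family of sets $\mathrm p\bigcap_nE_n$, where $(E_n)$ is an arbitrary sequence from $\mathcal A$. It contains $\mathcal A$ and the analytic sets. The usual quantifier manipulations, with countable choice, show that it is closed under projections, countable unions, countable intersections and continuous preimages.

The next lemma adapts Woodin's rank bound for strong $\infty$-Borel codes (see [3, Chapter 3]). Lemma 5.2(a) is what gives the precise bound $\lambda^+$.

**Lemma 7.1.** *Every wellfounded relation $\prec$ in $\Sigma$ has rank less than $\lambda^+$.*

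*Proof.* Write ${\prec}=\mathrm p\bigcap_nE_n$. Put $\mathfrak q_d=\mathfrak q_d(\vec E)$, $\zeta_d=\zeta(\mathfrak q_d)$, and ${\prec_d}=\mathrm p\operatorname{set}(\mathfrak q_d)$. By Lemma 4.1, ${\prec_d}\subseteq{\prec}$, and $x\prec y$ implies $x\prec_dy$ for a.e. $d$.

Let $\rho_d$ be the rank of $\prec_d$. The map
$$x\longmapsto[d\mapsto\operatorname{rank}_{\prec_d}(x)]$$
is strictly increasing along $\prec$. So the rank of $\prec$ is at most $[d\mapsto\rho_d]$.

By Lemma 3.2, $\prec_d$ is $\Sigma^1_1$ in a real belonging to a $\operatorname{Col}(\omega,\zeta_d)$-generic extension of $L[\mathfrak q_d]$. By (F5),
$$\rho_d<(\zeta_d^+)^{L[\mathfrak q_d]}.$$
Take the least injection $\rho_d\to\zeta_d$ in $L[\mathfrak q_d]$. These maps induce an injection of $[d\mapsto\rho_d]$ into $[d\mapsto\zeta_d]$.

Finally, $\zeta_d=\max(\operatorname{otp}Q_d,\operatorname{otp}\Pi_d+\omega)$, and $\Pi_d$ injects canonically into $Q_d$. By Lemma 5.2(a), $[d\mapsto\zeta_d]$ injects into $\lambda$. ∎

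**Lemma 7.2.** *Suppose $\operatorname{cf}(\lambda)=\omega$. There are sets $K_{\xi\eta}\in\mathcal A$, for $\xi,\eta<\lambda$, with the following property. Define $\xi\lhd_u\eta$ to mean $u\in K_{\xi\eta}$. Then*
$$\mathrm{WF}=\{u:\lhd_u\text{ is wellfounded}\}\notin\Sigma.$$

*Proof.* Choose an increasing sequence $(\lambda_n)$ cofinal in $\lambda$, and antichains $(N_\xi^n)_{\xi<\lambda_n}$. Apply Lemma 4.4 to the antichain $(N_\xi^n\times N_\eta^n)_{\xi,\eta<\lambda_n}$, ordered lexicographically, and put
$$K_{\xi\eta}^n=\{v:H(v,(\xi,\eta))\ne\emptyset\}.$$
For each $n$, this is an $\mathrm{OD}_S$ family in $\mathcal A$. Taking the sets $Z_{(\xi,\eta)}$ to be $\mathbb R$ or $\emptyset$, we see that every subset of $\lambda_n\times\lambda_n$ equals $\{(\xi,\eta):v\in K_{\xi\eta}^n\}$ for some $v$.

Put $K_{\xi\eta}=\{u:(u)_n\in K_{\xi\eta}^n\}$, where $n$ is least with $\xi,\eta<\lambda_n$. By countable choice, every binary relation on $\lambda$ is some $\lhd_u$. The restriction of the family $(K_{\xi\eta})$ to any $\lambda_n\times\lambda_n$ is $\mathrm{OD}_S$.

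Define a partial surjection $\pi$ from $\mathbb R$ onto $\lambda$ by $\pi(n,w)=\xi$ for $w\in N_\xi^n$. The set $\{(u,v,v'):\pi(v)\lhd_u\pi(v')\}$ equals
$$\bigcup_{n,m}\ \bigcup_{\xi<\lambda_n,\ \eta<\lambda_m}K_{\xi\eta}\times(\{n\}\times N_\xi^n)\times(\{m\}\times N_\eta^m).$$
Each inner union is in $\mathcal A$, so this set is in $\Sigma$.

If $\mathrm{WF}$ were in $\Sigma$, then
$$(u,v)\prec(u',v')\iff u=u'\in\mathrm{WF}\ \wedge\ \pi(v)\lhd_u\pi(v')$$
would be a wellfounded relation in $\Sigma$. Its rank would be at least the order type of every wellordering of $\lambda$, hence at least $\lambda^+$. This contradicts Lemma 7.1. ∎

The idea of deriving Suslin representations from such a rank bound is Becker's [1]. We carry it out with a perfect-set device adapted from Kechris [6].

**Theorem 7.3.** *If $\operatorname{cf}(\lambda)=\omega$, then every $B\in\Sigma$ is $\lambda$-Suslin.*

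*Proof.* By Lemma 4.3, choose a Wadge-cofinal sequence $(A^n)$ in $\mathcal A$, and put
$$J(c)=\bigoplus_nJ_{A^n}(c).$$
The graph of $J$ is a countable intersection of members of $\mathcal A$, so it is in $\Sigma$. By Corollary 5.4(b), for a cone of $c$, the real $J(c)$ computes every subset of $\omega$ in $M_c$.

For each real $r$ we define a continuous injection $e_r:\mathbb R\to2^\omega$. Enumerate, uniformly arithmetically in $r$, the dense subsets $D_0^r,D_1^r,\dots$ of $2^{<\omega}$ that are recursive in $r$. Let $s_\emptyset=\emptyset$. For $t\in2^{<\omega}$ and $i<2$, let $s_{t^\frown i}$ be the first extension of $s_t{}^\frown i$ in $D_{|t|}^r$. Fix a continuous injection $\iota:\mathbb R\to2^\omega$, and put
$$e_r(x)=\bigcup_ns_{\iota(x)\restriction n}.$$
The map $(r,x)\mapsto e_r(x)$ is Borel. For $c$ in the cone above, every value of $e_{J(c)}$ is Cohen generic over $M_c$.

Now put
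$$B^*=\{(c,y):\exists x\in B\ \ y=e_{J(c)}(x)\}.$$
The closure properties of $\Sigma$ give $B^*\in\Sigma$. By Lemma 7.2, $\mathrm{WF}\not\le_wB^*$. Wadge's lemma therefore gives a total $f_z$ such that
$$(c,y)\in B^*\iff\lhd_{f_z(c,y)}\text{ is illfounded}.$$

Fix $c\ge_Tz$ in the cone, and write $e=e_{J(c)}$. Since $e$ is injective,
$$x\in B\iff\lhd_{f_z(c,e(x))}\text{ is illfounded}.\tag{5}$$

For $\xi,\eta<\lambda$, let
$$C_{\xi\eta}=\{x:f_z(c,e(x))\in K_{\xi\eta}\}.$$
The model $M_c$ contains $z$, $c$, and a code for $K_{\xi\eta}$. By the forcing theorem, for $y$ Cohen generic over $M_c$, the truth of $f_z(c,y)\in K_{\xi\eta}$ is decided by a finite initial segment of $y$. Since $e$ is continuous and all its values are generic, each $C_{\xi\eta}$ is clopen.

Consequently
$$\{(x,h)\in\mathbb R\times\lambda^\omega:\forall n\ \ x\in C_{h(n+1),h(n)}\}$$
is closed. It is thus the set of branches of a tree on $\omega\times\lambda$. By (5), its projection is $B$. ∎

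Theorems 6.1 and 7.3 together give the following.

**Theorem 7.4** ($\mathsf{ZF}+\mathsf{DC}+\mathsf{AD}$). *For every set of ordinals $S$, either every set with an $\mathrm{OD}_S$ code is Suslin, or every set of reals is a section of a set with an $\mathrm{OD}_S$ code.* ∎

## 8. Proofs of the main theorems

We no longer assume DC.

**Proof of Theorem B.** Suppose $B$ has code $S$ and is not Suslin. Let $W\subseteq\mathbb R$ be arbitrary, and put $\mathcal N=L(S,W,\mathbb R)$. This model satisfies $\mathsf{ZF}+\mathsf{DC}+\mathsf{AD}$. Since membership in the projection of a tree is absolute, $B$ is not Suslin in $\mathcal N$. By Theorem 7.4, $W$ is a section of a set with a code that is $\mathrm{OD}_S$ in $\mathcal N$.

The model $\mathcal N$ depends only on $S$ and the Wadge rank of $W$, which is an ordinal. So that code is also $\mathrm{OD}_S$ in $V$. ∎

**Proof of Theorem A.** Assume $\mathsf{AD}+\mathsf{Unif}$. Iterating a uniformizing function gives $\mathsf{DC}_{\mathbb R}$. Let $B\subseteq\mathbb R$. By Proposition 3.3, $B$ has a code $S$.

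For each real $x$, the set $\mathbb R\cap\mathrm{OD}_{S,x}$ is wellorderable, hence countable. By $\mathsf{Unif}$, there is $F:\mathbb R\to\mathbb R$ such that
$$F(x)\notin\mathrm{OD}_{S,x}\qquad\text{for all }x.$$
If $B$ were not Suslin, Theorem B would make the graph of $F$ ordinal definable from $S$ and some real $z$. Then $F(z)\in\mathrm{OD}_{S,z}$, a contradiction. So every set of reals is Suslin.

It remains to check ordinal determinacy. We use the following theorem ([7]; [13, Theorem 2.2]): in $\mathsf{ZF}+\mathsf{DC}+\mathsf{AD}$, a game on an ordinal below $\Theta$ with Suslin and co-Suslin payoff is determined.

Let $\kappa<\Theta$, let $\pi:\kappa^\omega\to\mathbb R$ be continuous, and let $A\subseteq\mathbb R$. Choose a prewellordering $E$ of length $\kappa$. Choose a set of ordinals $S'$ coding $\pi$ and trees projecting to $A$ and $\neg A$.

The model $L(S',E,\mathbb R)$ satisfies $\mathsf{DC}+\mathsf{AD}+\kappa<\Theta$, and $\pi^{-1}[A]$ is Suslin and co-Suslin there. So one player has a winning strategy in that model. By countable choice for reals, the model contains all of $\kappa^\omega$, so the strategy wins in $V$. Hence $\mathsf{AD}^+$ holds. ∎
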